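# A short proof of the Raynaud–Obus good reduction criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite group with cyclic Sylow $p$-subgroups. Obus, extending a theorem of Raynaud, proved that a three-point $G$-cover over a $p$-adic field of small absolute ramification index has good reduction after a tame extension whose degree divides the exponent of the centre of $G$. We give a short proof that does not use stable reduction. It rests on an eigenvalue estimate and a comparison of Euler characteristics. The proof applies to any number of branch points with distinct reductions. It also gives potentially good reduction over base curves of any genus.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $K$ be an extension of $\operatorname{Frac}W(k)$ of finite degree $e$. Let $R$ be its valuation ring and $\pi$ a uniformizer. Thus $e$ is the valuation of $p$ in $K$.

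Let $\mathcal X$ be a connected smooth projective curve over $R$, with generic fibre $X$. The main case is $\mathcal X=\mathbb P^1_R$. A finite set $B\subset X(K)$ is *equidistant* if its points have distinct reductions. The set $\{0,1,\infty\}$ is an example.

A *$G$-cover* $f\colon Y\to X$ is a finite map of smooth projective geometrically connected $K$-curves such that $K(Y)/K(X)$ is Galois with group $G$. It has *good reduction* if the normalization $\mathcal Y$ of $\mathcal X$ in $K(Y)$ is smooth over $R$, the ramification points have distinct reductions, and $\mathcal Y_k\to\mathcal X_k$ is a tamely ramified $G$-cover. For a cover with three branch points, $\mathcal Y\to\mathcal X$ is then the stable model in the sense of [Ob3].

Let $S$ be a Sylow $p$-subgroup of $G$, and put $m=|N_G(S):C_G(S)|$. Our hypothesis is

$$
S\text{ is cyclic and } em<p-1. \tag{H}
$$

If $S$ is cyclic and nontrivial, the inequality says that $e$ is less than the number of conjugacy classes of elements of order $p$ in $G$ (see §2.1).

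**Theorem 1.** *Assume* (H). *Let $f\colon Y\to\mathbb P^1_K$ be a $G$-cover unramified outside an equidistant set $B$. Then $f$ has good reduction over $K(\pi^{1/d})$, for some integer $d$ that is prime to $p$ and divides the exponent of $Z(G)$. In particular, if $Z(G)=1$, then $f$ has good reduction over $K$.*

**Theorem 2.** *Assume* (H), *and let $\mathcal X$ have any genus. Every $G$-cover of $X$ unramified outside an equidistant set has good reduction over a finite extension of $K$.*

### Previous results

For $B=\{0,1,\infty\}$, Theorem 1 is the main theorem of Obus [Ob3, Theorem 5.2]. The case $|S|=p$ is due to Raynaud [Ra, Théorème 0]. Potentially good reduction for $S=1$ is due to Grothendieck [SGA1].

Bouw and Wewers [BW] extended Raynaud's criterion to certain four-point covers with $|S|=p$ and $m=2$. Phillips [Ph] proved Theorem 2 for covers of elliptic curves with one branch point, extending another result of Raynaud.

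All these extensions of Grothendieck's theorem analyse the stable reduction of a cover assumed to have bad reduction. Obus's proof is the only proof of his theorem that I know. It uses a vanishing cycles formula [Ob1], the construction of an auxiliary cover [Ra, Ob2], and Wewers's results on the reduction of metacyclic covers [We].

### What is new

The proof below uses none of this machinery, and no result from the papers of Raynaud or Obus. Its inputs are the textbook facts listed in §2. We study the valuation $v$ of $K(X)$ defined by the special fibre, without first making a large extension of $K$. There are two main points.

1. Hypothesis (H) forces the residue field extensions above $v$ to be separable (§3).
2. For an étale cover, this separability lets us apply Riemann–Hurwitz on the special fibre. The result is the reverse of a general genus inequality. Equality forces the reduced special fibre to be smooth and irreducible (§4).

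A base change to a Fermat curve removes the three branch points. It then follows quickly that the inertia group above $v$ is tame and central.

The number of branch points plays no role. Raynaud asked whether his criterion holds for $r$ equidistant branch points when $|S|=p$ and $r-2<p/m$ ([Ra, Question 6.2.2], as stated in [Ob3, §5]). Theorem 1 answers this affirmatively, with no bound on $r$ or $|S|$. To my knowledge, Theorems 1 and 2 are new in this generality.

### Credit for the ingredients

For cyclic $G$, Proposition 5 is a theorem of Miki [Mi]; see also [Ku]. Our proof adapts Minkowski's argument on torsion in congruence subgroups. Obus already uses (H) to bound the ramification above $v$ in [Ob3, Proposition 5.1]. Genus inequalities of the kind proved in §4 are classical; see Mathieu [Mh] and Matignon [Ma]. Step 1 of §5 is the usual branch cycle argument, and its conclusion is [Ra, Lemme 4.2.13]. The role of the centre in Step 4 corresponds to [Ra, Proposition 4.1.2]. We prove all of these in the form we need.

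## 2. Standard facts

### 2.1. Groups

An automorphism of a nontrivial cyclic $p$-group that fixes the elements of order $p$ has $p$-power order. Hence:

**(G1)** If a group of order prime to $p$ acts on a nontrivial cyclic $p$-group and fixes the elements of order $p$, then it acts trivially.

Suppose $S$ is cyclic, and let $Q\le S$ have order $p$. The Frattini argument gives $N_G(Q)=C_G(Q)N_G(S)$. Applying (G1) to $N_G(S)/C_G(S)$ gives $N_G(S)\cap C_G(Q)=C_G(S)$. Since all subgroups of order $p$ are conjugate, we obtain:

**(G2)** Every subgroup $Q\le G$ of order $p$ satisfies $|N_G(Q):C_G(Q)|=m$.

In particular, if $S\neq1$, there are $(p-1)/m$ conjugacy classes of elements of order $p$. We also use Burnside's transfer theorem:

**(G3)** If $m=1$, then $G$ has a normal subgroup $H$ of order prime to $p$ with $G/H\cong S$.

### 2.2. Valuations

Discrete valuations are normalized to have value group $\mathbb Z$. The words *unramified* and *tame* include separability of the residue extension.

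Let $E/F$ be a finite Galois extension of fields of characteristic $0$. Let $w$ be a discrete valuation of $E$ above a valuation $v$ of $F$, with maximal ideal $\mathfrak m$, residue field $\kappa(w)$ and uniformizer $t$. Let $D\supseteq I$ be its decomposition and inertia groups. For the next two facts, see [Se, I §7 and IV §2] and [Ne, II §9].

**(V1)** The residue extension is normal, with automorphism group $D/I$. If $q$ is its inseparable degree, then $|I|=q\cdot e(w/v)$. The map
$$
\theta\colon I\to\kappa(w)^\times,\qquad \theta(\sigma)=\sigma(t)/t \bmod \mathfrak m,
$$
is a homomorphism independent of $t$. Consequently $\theta(g\sigma g^{-1})=g(\theta(\sigma))$ for $g\in D$.

In residue characteristic $0$, the map $\theta$ is injective. In residue characteristic $p$, its kernel $P$ is a $p$-group, and $I=P\rtimes T$ with $T$ cyclic of order prime to $p$. The extension $E^P/F$ is tame at $w$, with ramification index $|T|$.

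**(V2)** Suppose $q=1$ and $Q\le P$ has order $p$. Then, for some $i\ge1$, the formula $\sigma\mapsto\sigma(t)/t-1$ defines an injective homomorphism $Q\to\mathfrak m^i/\mathfrak m^{i+1}$ independent of $t$.

We also use Abhyankar's lemma.

**(V3)** Let $E_1/F$ and $F'/F$ be finite extensions, and fix a discrete valuation of a compositum $E_1F'$. At this valuation, suppose that $E_1/F$ is tame and that its ramification index divides that of $F'/F$. Then $E_1F'/F'$ is unramified there.

### 2.3. Curves over $R$

We use the Riemann–Roch and Riemann–Hurwitz formulas, and the constancy of $\chi(\mathcal O)$ in a flat projective family. We also use the following two theorems.

- *Connectedness:* a connected projective $R$-scheme has connected special fibre.
- *Purity* [SGA1, X §3]: a finite normal cover of a regular scheme that is unramified in codimension one is étale.

From now on, $F=K(X)$, and $v$ is the valuation of $F$ defined by $\mathcal X_k$. Thus $v(\pi)=1$ and $v(p)=e$. The following consequence of purity is well known.

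**Lemma 3.** *Let $E/F$ be a finite Galois extension that is unramified at $v$. Suppose that on $X$ it is ramified only in an equidistant set $B$, with indices prime to $p$. Then the normalization $\mathcal Y$ of $\mathcal X$ in $E$ is smooth over $R$. If $E/F$ comes from a $G$-cover, that cover has good reduction.*

*Proof.* Write the completed local ring at a closed point of $\mathcal X$ as $R[[z]]$. If a point of $B$ reduces to this point, choose $z$ to vanish on it. Let $n$ be the ramification index along $z=0$, and let $A$ be the completed local ring of $\mathcal Y$ at a point above.

By (V3), the normalized compositum of $A$ and $R[[z^{1/n}]]$ is unramified in codimension one over $R[[z^{1/n}]]$. By purity it is étale over this ring, and hence equal to it, because $k$ is algebraically closed. So $A\subseteq R[[z^{1/n}]]$. Equality holds because $A$ is normal and has ramification index $n$ along $z=0$. This local description, with the connectedness of $\mathcal Y_k$, gives both assertions. ∎

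## 3. The residue extension is separable

**Lemma 4.** *Let $\mathcal O$ be a discrete valuation ring of mixed characteristic $(0,p)$ in which $p$ has valuation $a$. Suppose $\mathcal O$ has an automorphism $\sigma$ of order $p^n>1$ that acts trivially on the residue field. Then $a\ge p^{n-1}(p-1)$.*

*Proof.* Let $\mathfrak m$ be the maximal ideal. On each line $\mathfrak m^j/\mathfrak m^{j+1}$, the automorphism $\sigma$ acts by a $p$-power root of unity in characteristic $p$, hence trivially. Therefore
$$
(\sigma-1)^a\mathcal O\subseteq\mathfrak m^a=p\mathcal O .
$$
So $(\sigma-1)^a/p$ is an endomorphism of $\mathcal O$, which is a finite free module over the discrete valuation ring $\mathcal O^\sigma$. Its eigenvalues are thus integral over $\mathcal O^\sigma$.

Since $\sigma$ has order $p^n$ and the characteristic is $0$, some primitive $p^n$-th root of unity $\zeta$ is an eigenvalue of $\sigma$. Hence $(\zeta-1)^a/p$ is integral over $\mathcal O^\sigma$. As $p$ is a unit times $(\zeta-1)^{p^{n-1}(p-1)}$, the inequality follows. ∎

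**Proposition 5.** *Let $E/F$ be Galois with group $G$, and assume* (H). *Then the residue extension at every valuation $w$ above $v$ is separable.*

*Proof.* Write $I=P\rtimes T$ as in (V1), with $P$ cyclic of order $p^n$. Suppose that the inseparable degree $q$ is not $1$. Then $q\ge p$ and $n\ge1$.

Let $T_0\le T$ be the centralizer in $T$ of the subgroup of order $p$ of $P$. By (G2), $|T:T_0|\le m$. By (G1), $T_0$ centralizes $P$. So $P$ acts faithfully on the field $E^{T_0}$, and trivially on its residue field at $w$.

By (V1), the ramification indices of $E/F$ and $E/E^{T_0}$ at $w$ are $|I|/q$ and $|T_0|$. The valuation of $p$ in $E^{T_0}$ is therefore
$$
\frac{e\,|I|}{q\,|T_0|}=e\cdot|T:T_0|\cdot\frac{p^n}{q}\ \le\ em\,p^{n-1}\ <\ p^{n-1}(p-1).
$$
This contradicts Lemma 4. ∎

## 4. Étale covers with separable residue extensions

This section does not use (H).

**Proposition 6.** *Let $E/F$ be a finite Galois extension that is unramified at all closed points of $X$ and has separable residue extensions above $v$. Let $\varepsilon$ be its ramification index above $v$. Let $\mathcal Y$ be the normalization of $\mathcal X$ in $E$, and put $W=(\mathcal Y_k)_{\mathrm{red}}$.*

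*(a) The curve $W$ is smooth and irreducible. In particular, there is only one valuation $w$ of $E$ above $v$.*

*(b) For every closed point $y\in W$, there is $t\in\mathcal O_{\mathcal Y,y}$ such that $t^\varepsilon/\pi$ is a unit of $\mathcal O_{\mathcal Y,y}$.*

*Proof.* Put $n=[E:F]$. The components of $W$ correspond to the valuations above $v$, and each has multiplicity $\varepsilon$ in $\mathcal Y_k$. Let $\nu\colon\widetilde W\to W$ be the normalization, which is a possibly disconnected smooth curve. The map $\widetilde W\to\mathcal X_k$ is separable of total degree $n/\varepsilon$. Riemann–Hurwitz gives
$$
\varepsilon\,\chi(\mathcal O_{\widetilde W})\le n\,\chi(\mathcal O_{\mathcal X_k}). \tag{1}
$$

For $j\geq 0$, let $\mathcal J_j\subseteq\mathcal O_{\mathcal Y}$ be the ideal of functions that vanish to order at least $j$ along every component of $W$. Since $\mathcal Y$ is normal, $\mathcal J_{j+\varepsilon}=\pi\mathcal J_j$. So $\mathcal O_{\mathcal Y_k}$ has a filtration with quotients
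$$
\mathcal M_j=\mathcal J_j/\mathcal J_{j+1},\qquad 0\le j<\varepsilon .
$$
By construction, $\mathcal M_j$ is a torsion-free $\mathcal O_W$-module of rank one on each component. Let $\mathcal L_j$ be the line bundle $\nu^*\mathcal M_j/\text{torsion}$ on $\widetilde W$. The natural map $\mathcal M_j\to\nu_*\mathcal L_j$ is injective, with cokernel of finite length.

The rule $s_1\otimes\dots\otimes s_\varepsilon\mapsto s_1\cdots s_\varepsilon/\pi^j$ defines a map
$$
\mu_j\colon\mathcal M_j^{\otimes\varepsilon}\to\mathcal O_W
$$
that is an isomorphism at the generic points of $W$. It induces an injection $\mathcal L_j^{\otimes\varepsilon}\to\mathcal O_{\widetilde W}$. Hence $\deg\mathcal L_j\le0$, and Riemann–Roch gives
$$
\chi(\mathcal M_j)\le\chi(\mathcal L_j)\le\chi(\mathcal O_{\widetilde W}). \tag{2}
$$

Now $\mathcal Y_K\to X$ is étale of degree $n$, so $\chi(\mathcal O_{\mathcal Y_K})=n\,\chi(\mathcal O_X)$. By flatness, the same relation holds on the special fibres. Combining it with (2) and (1), we get
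$$
n\,\chi(\mathcal O_{\mathcal X_k})
=\chi(\mathcal O_{\mathcal Y_k})
=\sum_{j=0}^{\varepsilon-1}\chi(\mathcal M_j)
\le\varepsilon\,\chi(\mathcal O_{\widetilde W})
\le n\,\chi(\mathcal O_{\mathcal X_k}).
$$
So equality holds throughout (2). That is, $\mathcal M_j=\nu_*\mathcal L_j$ and $\deg\mathcal L_j=0$ for $0\le j<\varepsilon$.

For $j=0$ this says that $\mathcal O_W=\nu_*\mathcal O_{\widetilde W}$, so $W$ is smooth. It is also connected, hence irreducible. This proves (a).

For (b), take $t=\pi$ if $\varepsilon=1$. If $\varepsilon>1$, then $\mathcal M_1$ is a line bundle of degree $0$ on $W$, so the nonzero map $\mu_1$ is an isomorphism. Any $t\in\mathcal J_{1,y}$ lifting a generator of $\mathcal M_{1,y}$ then has the required property. ∎

**Corollary 7.** *In Proposition 6, suppose that $\varepsilon$ is a power of $p$. Let $Q$ be a subgroup of order $p$ of the inertia group of $w$. Then every $K$-automorphism $g$ of $E$ that preserves $w$ and normalizes $Q$ centralizes $Q$.*

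*Proof.* Let $i$ be as in (V2), and let $t$ be a uniformizer for $w$. Define $u\colon Q\to k(W)$ by
$$
u(\sigma)=\text{the residue of }\ \frac{(\sigma(t)/t-1)^{\varepsilon}}{\pi^{i}} . \tag{3}
$$
By (V2), the map $u$ is independent of $t$. It is injective by (V2), because raising to the power $\varepsilon$ is injective on a field of characteristic $p$.

We claim that each $u(\sigma)$ is constant. Let $y\in W$ be a closed point, put $A=\mathcal O_{\mathcal Y,y}$, and choose $t$ as in Proposition 6(b). This $t$ is a uniformizer for $w$ and a unit of $A[1/\pi]$. Since $\sigma$ acts trivially on $W$, it preserves $A$. So the fraction in (3) lies in $A[1/\pi]$. It has no pole along $W$, and $A$ is normal, so it lies in $A$. Thus $u(\sigma)$ is regular at every point of the connected projective curve $W$, and $u(\sigma)\in k$.

Computing $u(g\sigma g^{-1})$ with the uniformizer $g(t)$ now gives
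$$
u(g\sigma g^{-1})=g(u(\sigma))=u(\sigma).
$$
Since $u$ is injective, $g\sigma g^{-1}=\sigma$. ∎

## 5. Proof of Theorem 1

Put $E=K(Y)$. Fix a valuation $w$ of $E$ above $v$, with inertia group $I=P\rtimes T$. Let $N$ be the prime-to-$p$ part of $|G|$. Note that $K$ contains the $N$-th roots of unity.

**Step 1. The branching indices of $f$ divide $N$.**

Suppose that the inertia group of a closed point $y\in Y$ above $B$ contains a subgroup $Q$ of order $p$. By (V1), $Q$ is identified with the group of $p$-th roots of unity in the residue field $K(y)$. This identification is equivariant for the decomposition group of $y$, which surjects onto $\operatorname{Gal}(K(y)/K)$. Hence $[K(\zeta_p):K]\le m$ by (G2).

The valuation of $p$ in $K(\zeta_p)$ is therefore at most $em<p-1$. This is impossible, because $p$ is a unit times $(\zeta_p-1)^{p-1}$.

**Step 2. A Kummer base change.**

Enlarge $B$ if necessary and change the coordinate $x$ by an element of $\mathrm{PGL}_2(R)$. We may then assume that $B=\{\infty,b_1,\dots,b_r\}$, with $r\ge1$ and all $b_j\in R$. Put $K'=K(\pi^{1/N})$, with valuation ring $R'$, and
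$$
F'=K'F\bigl(h_1^{1/N},\dots,h_r^{1/N}\bigr),\qquad h_j=x-b_j .
$$
This field has two properties.

- **(i)** The extension $F'/F$ is Galois of degree prime to $p$, with ramification index $N$ at each point of $B$.
- **(ii)** The normalization $\mathcal X'$ of $\mathcal X$ in $F'$ is smooth over $R'$.

Property (i) is Kummer theory. The extension $F'/K'F$ is branched only in $B$, and it is unramified along the special fibre because $v(h_j)=0$. So (ii) follows from Lemma 3, applied over $R'$. For $B=\{0,1,\infty\}$, the curve $\mathcal X'$ is simply the Fermat curve of degree $N$.

By (ii) and connectedness, the special fibre of $\mathcal X'$ is irreducible. So there is only one valuation $v'$ of $F'$ above $v$, and $e(v'/v)=N$.

**Step 3. The group $G$ preserves $w$, and if $P\ne1$ then $m=1$.**

Put $E'=EF'$, and let $w'$ be a valuation of $E'$ above $w$. By Step 1, (i) and (V3), the extension $E'/F'$ is unramified at all closed points of the generic fibre of $\mathcal X'$.

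The residue extension of $E/F$ at $w$ is separable by Proposition 5. That of $E'/E$ at $w'$ is separable because $E'/E$ is Galois of degree prime to $p$. Hence the residue extensions of $E'/F$ and $E'/F'$ at $w'$ are separable.

So Proposition 6 applies to $E'/F'$, over $R'$. It shows that $w'$ is the only valuation of $E'$ above $v'$, and hence the only one above $v$. Therefore $w$ is the only valuation of $E$ above $v$, and $G$ preserves it.

Let $I'$ be the inertia group of $w'$ in $\operatorname{Gal}(E'/F')$. By (V3), $E^PF'/F'$ is unramified at $w'$, so restriction to $E$ embeds $I'$ in $P$. On the other hand, $e(w'/v)=N|I'|$ is divisible by $e(w/v)=|I|$, and hence by $|P|$. So restriction is an isomorphism $I'\cong P$. In particular, $e(w'/v')$ is a power of $p$.

Suppose that $P\ne1$, and let $Q'$ be the subgroup of order $p$ of the cyclic group $I'$. Since $Y$ is geometrically connected, $\operatorname{Gal}(E'/K'F)$ surjects onto $G$. Each element of $\operatorname{Gal}(E'/K'F)$ preserves $F'$ and $w'$, so it normalizes $I'$ and $Q'$. By Corollary 7, applied over $K'$, it centralizes $Q'$. Thus $G$ has a central subgroup of order $p$, and $m=1$ by (G2).

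**Step 4. Conclusion.**

Suppose that $P\ne1$. By Step 3 and (G3), $G$ has a quotient isomorphic to the nontrivial $p$-group $S$. The corresponding cover of $\mathbb P^1_K$ is geometrically connected, and it is étale by Step 1. This contradicts Riemann–Hurwitz. Hence $P=1$.

So $I$ is cyclic of order $d$ prime to $p$, and the character $\theta$ of (V1) is injective. Its values are roots of unity, so they lie in $k$. Every $g\in G$ preserves $w$, so
$$
\theta(g\sigma g^{-1})=g(\theta(\sigma))=\theta(\sigma)\qquad(\sigma\in I).
$$
Therefore $I\subseteq Z(G)$, and $d$ divides the exponent of $Z(G)$.

By (V3), the base change of $f$ to $K(\pi^{1/d})$ is unramified along the special fibre. By Step 1 and Lemma 3, it has good reduction. ∎

## 6. Proof of Theorem 2

Steps 1 and 3 did not use that $X=\mathbb P^1_K$. We adapt the other two steps.

For Step 2, enlarge $B$ so that $B=\{b_0,\dots,b_r\}$ with $r\ge1$. The Jacobian of $\mathcal X$ is an abelian scheme over $R$, on which multiplication by $N$ is finite, étale and surjective. Since $R$ is complete with algebraically closed residue field, the group of $R$-points of the Jacobian is $N$-divisible. This group is $\operatorname{Pic}^0(X)$, because $X$ has a $K$-point. Hence there are $h_j\in F^\times$ with
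$$
\operatorname{div}(h_j)\equiv[b_j]-[b_0]\pmod{N\operatorname{Div}(X)} .
$$
Multiplying by powers of $\pi$, we may assume that $v(h_j)=0$. The field $F'$ defined with these $h_j$ satisfies (i) and (ii), for the same reasons as before. So the conclusion of Step 3 holds.

By (V3) and Lemma 3, it suffices to find a finite extension of $K$ over which the inertia groups along the special fibre have order prime to $p$. If $P=1$, we take $K$ itself.

Otherwise $m=1$. Let $H$ be as in (G3). By Step 1, the $S$-cover $Y/H\to X$ is étale, so it is given by a character $\psi\colon\pi_1(X)\to S$. Restricting $\psi$ to the point $b_0$ gives a character $\psi_0$ of $\operatorname{Gal}(\overline K/K)$, which we also view as a character of $\pi_1(X)$. Then $\psi\psi_0^{-1}$ defines an étale $S$-cover $V\to X$. This cover has a $K$-point above $b_0$, and it becomes isomorphic to $Y/H$ over a finite extension $L$ of $K$.

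The group $S$ satisfies (H), so Propositions 5 and 6 apply to $K(V)/F$. The $K$-point of $V$ extends to an $R$-point of the normalization of $\mathcal X$ in $K(V)$. Evaluating the unit $t^\varepsilon/\pi$ of Proposition 6(b) at this point shows that $\pi$ is a unit times an $\varepsilon$-th power in $R$. Hence $\varepsilon=1$, and $K(V)/F$ is unramified at $v$.

It follows that $(Y/H)_L\to X_L$ is unramified along the special fibre. So the inertia groups of $f_L$ along the special fibre lie in $H$, whose order is prime to $p$. ∎
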